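\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\md{\mathcal{D}}
\def\cO{\mathcal{O}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cB{\mathcal{B}}
\def\cZ{\mathcal{Z}}
\def\cV{\mathcal{V}}
\def\smin{\smallsetminus}
\def\RG{\mathbf{R}\Gamma}
\newcommand{\sh}[1]{\langle #1\rangle}

\title[Spanning trees and cubic curves]{Spanning tree cohomology of links and cubic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kriz and Kriz proved that the spanning tree cohomology of Baldwin, Ozsv\'ath and Szab\'o, taken in characteristic $2$ with algebraically independent weights, is a link invariant. We extend this to every characteristic and to all weights which are non-trivial on circuits and bonds, and show that for knots the choice of such weights is immaterial. This comes from a stronger invariant, a complex of free modules over the ring $\Z[a_1,a_2,a_3,a_4,a_6]$ of Weierstrass coefficients. Its fiber at the cuspidal cubic gives reduced odd Khovanov homology. For links of non-zero determinant, the nodal cubic gives spanning tree cohomology, and a smooth cubic gives the determinant and the signature.
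\end{abstract}

\maketitle

\section{Introduction}

Several link homology theories have models in which the generators are indexed by spanning trees and the differential is given by explicit rational functions. Baldwin and Levine \cite{bl} found one for knot Floer homology. Roberts \cite{rob} constructed another, which Jaeger \cite{jae} identified, for knots, with reduced Khovanov homology in characteristic $2$, and which Manion \cite{man} lifted to odd Khovanov homology \cite{ors}. Baldwin, Ozsv\'ath and Szab\'o obtained such a complex from the twisted Heegaard Floer homology of the branched double cover. Kriz and Kriz \cite{kk} proved that the ranks of its cohomology, called BOS cohomology, are link invariants.

BOS cohomology differs from Khovanov homology, already for the knot $8_{19}$. The theorem of \cite{kk} requires characteristic $2$ and one independent transcendental weight per crossing, which makes computations very difficult \cite{ek}. It is asked in \cite[Section 3]{kk} whether the independence can be weakened, for instance to a single variable. Special weights are shown there only to give an upper bound.

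The purpose of this paper is to answer that question, and to lift BOS cohomology to the integers, by deriving it from a more general invariant. The weights of the BOS complex lie in the multiplicative group, which is the smooth locus of a nodal cubic curve. We replace this curve by the universal Weierstrass cubic, and obtain a complex over $\Z[a_1,a_2,a_3,a_4,a_6]$ whose bigraded homotopy type is a link invariant. It specializes both to BOS cohomology and to odd Khovanov homology. It follows that the BOS cohomology of a knot with $n$ crossings can be computed exactly over a field with at most $2n+2$ elements. We also get restrictions on the shape of odd Khovanov homology.

Some related ideas should be credited. Lekili and Perutz \cite{lp} showed that Weierstrass cubics parametrize the $A_\infty$-structures on the Ext algebra of the structure sheaf and a point, and Polishchuk \cite{pol} studied the triple products on cubics, of which the coefficients of our differential are examples. These results motivated the construction, though we do not use them. Odd Khovanov homology was described in terms of graphs and arrangements by Bloom \cite{bloom} and by Dancso and Licata \cite{dl}. The operators of Section \ref{scusp} are analogues of the dot operators of \cite{man,mw2}. Other deformations of the odd Khovanov complex are due to Szab\'o and Beier \cite{sz,bei} and, by abelian gauge theory, to Daemi \cite{dae}. We do not identify ours with either of them.

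We use neither Floer homology nor the invariance theorem of \cite{kk}. The results are stated in Section \ref{snot}. In Section \ref{sfund} we attach a sheaf to a graph and prove a fundamental lemma on deleting an edge. The Reidemeister moves are treated in Sections \ref{sr2} and \ref{sr3}, and the three kinds of cubics in Sections \ref{scusp}, \ref{snode} and \ref{ssmooth}.

\section{Preliminaries, and statement of the main result}\label{snot}

Graphs are finite and connected, and may have loops and multiple edges. Their edges are oriented and ordered arbitrarily. For a graph $\Gamma$ with edge set $E$, let $\cZ\subset\Z^E$ and $\cB\subset\Z^E$ be the lattices of cycles and of coboundaries. Each is the orthogonal complement of the other, and for a spanning tree $T$ the projections $\cB\to\Z^T$ and $\cZ\to\Z^{E\smin T}$ are isomorphisms. Oriented circuits are elements of $\cZ$, and oriented {\em bonds} (minimal cuts) are elements of $\cB$.

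Let $\md\subset S^2$ be a connected generic projection of an oriented link $L$, with a checkerboard coloring. Its {\em black graph} $\Gamma$ has a vertex for each black face and an edge for each crossing. As in \cite{kk}, an edge $e$ has {\em height} $h(e)=0$ if turning it counter-clockwise by $45^\circ$ gives the overpass, and $h(e)=1$ otherwise. Put $\epsilon_e=1-2h(e)$. Let $r+1$ be the number of vertices, $n_0$ the number of edges of height $0$, and $n_\pm$ the numbers of positive and negative crossings. The {\em Goeritz form} on $\cB$ is $Q(b,b')=\sum\epsilon_eb_eb'_e$. By \cite{gl},
\begin{equation}\label{egl}
\det(L)=|\det Q|,\qquad \sigma(L)=n_0-n_--\operatorname{sign}Q,
\end{equation}
where the signature is normalized to be $2$ on the right-handed trefoil. The radical of $Q$ is
$$N(\md)=\{b\in\cB\mid \epsilon b\in\cZ\},\qquad (\epsilon b)_e=\epsilon_eb_e.$$
It is zero exactly when $\det(L)\neq0$, and in particular for knots.

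A {\em system of weights} in a field $k$ is a pair of homomorphisms $\alpha:\cZ\to k^\times$, $\beta:\cB\to k^\times$. We call it {\em admissible} if $\alpha(c)\ne1$ for every circuit $c$ and $\beta(b)\neq1$ for every bond $b$. Its {\em holonomy} is
$$\chi:N(\md)\to k^\times,\qquad \chi(b)=\alpha(\epsilon b)\beta(b).$$
The holonomy is {\em generic} if its values on a basis are algebraically independent over the prime field.

Let $C(\md,\alpha,\beta)$ be the $k$-vector space on the spanning trees of $\Gamma$, where $T$ has degree $(h(T)-n_-)/2$ and
$$h(T)=\sum_{e\in T}h(e)+\sum_{e\notin T}(1-h(e)).$$
Suppose that $T'=(T\smin e)\cup f$ is also a spanning tree, with $h(e)=0$ and $h(f)=1$. Let $b$ be the bond separating the components of $T\smin e$, and $c$ the circuit in $T\cup f$, oriented so that $b_e=1$ and $c_f=b_f$. Let $n(T,f)$ be the number of edges of height $1$ in $T$ which precede $f$. For admissible weights, put
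\begin{equation}\label{epsi}
\Psi(T)=\sum_{T'}(-1)^{n(T,f)}\left(\frac1{1-\beta(b)}-\frac1{1-\alpha(c)}\right)T'.
\end{equation}
Reversing both $b$ and $c$ changes only the sign of a coefficient. So in characteristic $2$ this is the differential of \cite{kk}, whose face and vertex variables are the values of $\alpha$ on boundaries of faces and of $\beta$ on the cuts around vertices. The independence condition (C) of \cite{kk} implies that the weights are admissible and that the holonomy is generic.

Let $A=\Z[a_1,a_2,a_3,a_4,a_6]$, and let $C\subset\mathbb{P}^2_A$ be the cubic
\begin{equation}\label{ecubic}
Y^2+a_1XY+a_3Y=X^3+a_2X^2+a_4X+a_6.
\end{equation}
A Weierstrass equation over a field $k$ makes $k$ an $A$-algebra. We write bidegrees as $(i,j)\in\frac12\Z\times\Z$, and give $a_n$ the bidegree $(0,-n)$. Our main result consists of the following two theorems.

\begin{theorem}\label{t1}
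To each connected projection $\md$ of an oriented link $L$ one can assign a finitely generated free bigraded $A$-module $K(\md)$, with a differential of bidegree $(1,1)$, so that the following hold.
\begin{enumerate}
\item The bigraded homotopy type of $K(\md)$ depends only on $L$. For a knot, it is independent of the orientation.
\item Setting all $a_n=0$ gives the reduced odd Khovanov complex over $\Z$ of the mirror image of $\md$, with homological degree $j$ and quantum degree $2(j-i)$.
\item Let $\det(L)\neq0$, and let $k$ be any field, with the cubic $Y^2+XY=X^3$. For all admissible weights in $k$,
$$H^i(K(\md)\otimes_Ak)\cong H^i(C(\md,\alpha,\beta),\Psi).$$
\item Let $\det(L)\neq0$, and let $k$ be a field with a smooth cubic. Then $H^i(K(\md)\otimes_Ak)$ has dimension $\det(L)$ for $i=\sigma(L)/2$, and is zero otherwise.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t2}
For admissible weights in any field, $\Psi\circ\Psi=0$. If $\md$ and $\md'$ are connected projections of the same oriented link $L$, there is an isomorphism $N(\md)\cong N(\md')$, the identity if the colored projections are equal, such that
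$$\dim_kH^i(C(\md,\alpha,\beta))=\dim_kH^i(C(\md',\alpha',\beta'))$$
for any two admissible systems in $k$ whose holonomies correspond. For generic holonomy, these dimensions depend only on $L$ and the characteristic of $k$, and they vanish if $L$ is split.
\end{theorem}

The main theorem of \cite{kk} is contained in the last sentence. We also get the following answer to the question raised there.

\begin{corollary}\label{cone}
Let $\det(L)\neq0$, and let $\md$ have $n$ crossings. Let $k$ have characteristic $2$, and let $t\in k^\times$ have order greater than $n$. Give the weight $t$ to all faces but one and to all vertices but one of $\Gamma$. The resulting complex computes the ranks of the BOS cohomology of $L$. In particular, one may take $k=\F_2(t)$, or $k=\F_{2^s}$ with $2^s>n+1$.
\end{corollary}

\begin{proof}
The boundaries of the chosen faces form a basis of $\cZ$, and the cuts around the chosen vertices form a basis of $\cB$. Up to sign, a circuit or a bond is a sum of $\ell$ basis elements with $1\le\ell\le n$. So the weights are admissible, and Theorem \ref{t2} applies with $N(\md)=0$.
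\end{proof}

\noindent{\bf Comment:} It is not enough to assume that the denominators which occur in \eqref{epsi} are non-zero. Take two vertices joined by edges $e,e'$ of height $0$ and by three edges of height $1$. This is a projection of the unknot. If $\alpha$ is $1$ on the circuit formed by $e,e'$ and the weights are otherwise independent, then $\Psi$ has rank $1$, and the cohomology has dimension $3$ instead of $1$.

\section{The fundamental lemma}\label{sfund}

Products of schemes are taken over $A$. Let $o$ be the point at infinity of $C$, and $G\subset C$ the smooth locus over $A$. Write $[t]$ for the divisor of a point $t$ of $G$, and $\cL_t=\cO([t]-[o])$. Recall \cite[II.2.7]{dr} that $G$ is a commutative group scheme with origin $o$, that it acts on $C$ by translations $\tau_t$, and that $\cL_{s+t}\cong\cL_s\otimes\cL_t$ locally on the base. Inversion also extends to $C$, so the orientations of edges will not matter. Since \eqref{ecubic} can be solved for $a_6$, the total space of $C$ is regular. The complement of $G$ has codimension $2$ in it, and therefore
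\begin{equation}\label{ehart}
(G\hookrightarrow C)_*\cO_G=\cO_C.
\end{equation}

Give $a_n,X,Y$ the {\em internal degrees} $n,2,3$. This defines an action of $\mathbb{G}_m$, and the sheaves and canonical maps over $A$ below are equivariant. The local parameter $z=-X/Y$ at $o$ has internal degree $-1$. The modules $\cO([o])|_o\cong H^1(C,\cO)$ are free on a generator of internal degree $1$.

For a graph $\Gamma$, consider the subgroups
$$H_\Gamma=\cB\otimes G,\qquad W_\Gamma=\cZ\otimes G$$
of $G^E$. A spanning tree $T$ identifies them with $G^T$ and $G^{E\smin T}$. Let $\iota:H_\Gamma\to C^E$ be the inclusion, and define a quasi-coherent sheaf of algebras by the {\em underived} direct image
$$\cF_\Gamma=\iota_*\cO_{H_\Gamma}.$$
Let $x_e:C^E\to C$ be the projections. For $m\in\Z^E$, put $\cO(m)=\bigotimes x_e^*\cO(m_e[o])$ and $\cF_\Gamma(m)=\cF_\Gamma\otimes\cO(m)$. We identify edges with basis vectors of $\Z^E$. The complex $K(\md)$ will be a finite free model of
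\begin{equation}\label{edef}
\RG(C^E,\cF_\Gamma(\epsilon)),
\end{equation}
in which an element of cohomological degree $\mu$ and internal degree $\nu$ has the bidegree
\begin{equation}\label{ebideg}
i=\mu+\tfrac12(n_0-r-n_-),\qquad j=\mu-\nu+n_0-n_+.
\end{equation}

\begin{lemma}\label{leasy}
\begin{enumerate}
\item If $e$ is a loop, or is parallel to $f$ with the same orientation, then $\cF_\Gamma$ is the direct image of $\cF_{\Gamma\smin e}$ under the closed embedding $x_e=o$, resp.\ $x_e=x_f$.
\item If $e$ is a bridge, then $\cF_\Gamma=\cO_C\boxtimes\cF_{\Gamma/e}$.
\item If $e$ is not a loop, there is an automorphism of $G\times C^{E\smin e}$ over $G$, equal to the identity over $o$, which identifies the restriction of $\cF_\Gamma$ with $\cO_G\boxtimes\cF_{\Gamma/e}$. In particular, restriction to $x_e=o$ gives an exact sequence
\begin{equation}\label{econ}
0\to\cF_\Gamma(-e)\to\cF_\Gamma\to\cF_{\Gamma/e}\to0.
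\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $\iota$ factors through the embedding. In (2), $H_\Gamma=G\times H_{\Gamma/e}$, and we apply \eqref{ehart} and flat base change. In (3), choose $b\in\cB$ with $b_e=1$. The automorphism $(t,(x_f))\mapsto(t,(\tau_{b_ft}x_f))$ carries $G\times H_{\Gamma/e}$ onto $H_\Gamma$, and flat base change applies again.
\end{proof}

\begin{lemma}\label{lsquare}
On $W_\Gamma\times H_\Gamma$, with coordinates $(w,x)$, the line bundle $\bigotimes_ex_e^*\cL_{w_e}$ is pulled back from $W_\Gamma$.
\end{lemma}

\begin{proof}
Over the generic point of $W_\Gamma$ the cubic is smooth, so the pullback of a line bundle of degree $0$ along a homomorphism is additive in the homomorphism. Let $b^f$, $f\in T$, be the basis of $\cB$ given by a spanning tree, so that $x_e=\sum_fb^f_ex_f$. On the generic fiber, our bundle is thus the product of the $x_f^*\cL_{t_f}$ with $t_f=\sum_eb_e^fw_e=o$, and is trivial. Now $W_\Gamma$ is regular, and $W_\Gamma\times H_\Gamma\to W_\Gamma$ is smooth with integral fibers. Hence every divisor which misses the generic fiber is a pullback.
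\end{proof}

Put $\Theta(\Gamma)=H^0(H_\Gamma,\cO(1,\dots,1))$. If $e$ is neither a loop nor a bridge, then $H_{\Gamma\smin e}=H_\Gamma$ contains $H_{\Gamma/e}$ as the divisor $x_e=o$. Trivializing $\cO([o])|_o$, we get an exact sequence
\begin{equation}\label{etheta}
0\to\Theta(\Gamma\smin e)\to\Theta(\Gamma)\to\Theta(\Gamma/e).
\end{equation}

\begin{lemma}\label{ltheta}
The last map of \eqref{etheta} is onto, and $\Theta(\Gamma)$ is a free $A$-module for every $\Gamma$.
\end{lemma}

\begin{proof}
The bundle $\bigotimes x_e^*\cO([w_e])$ on $W_\Gamma\times H_\Gamma$ has a canonical section, the product of the canonical sections of the factors. By Lemma \ref{lsquare}, this bundle is $\cO(1,\dots,1)$ tensored with a line bundle from $W_\Gamma$. The completion of $W_\Gamma$ along its origin has the coordinate ring $A[[w]]=A[[z(w_f):f\notin T]]$, for any spanning tree $T$. Trivializing the second bundle there, we expand the canonical section as a power series
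$$\theta_\Gamma\in\Theta(\Gamma)[[w]].$$
Since $H^0(H_\Gamma,\cO)=A$ by \eqref{ehart}, the series is well defined up to a unit of $A[[w]]$. So the $A$-span $\Theta'(\Gamma)$ of its coefficients is independent of all choices.

Let $e$ be neither a loop nor a bridge, and choose $T$ not containing $e$, so that $z(w_e)$ is one of the variables. The subgroup $w_e=o$ is $W_{\Gamma\smin e}$, and $W_\Gamma=W_{\Gamma/e}$. Looking at the factor belonging to $e$, we find that up to units,
$$\theta_\Gamma|_{w_e=o}=\theta_{\Gamma\smin e},\qquad \theta_\Gamma|_{x_e=o}=z(w_e)\,\theta_{\Gamma/e}.$$
Multiplication by a variable does not change the span of the coefficients. Hence $\Theta'(\Gamma)$ contains $\Theta'(\Gamma\smin e)$ and maps onto $\Theta'(\Gamma/e)$.

If every edge is a loop or a bridge, then $\Theta(\Gamma)$ is a tensor power of $H^0(C,\cO([o]))=A$, and $\theta_\Gamma$ is its generator times the product of the variables. So $\Theta'=\Theta$ in this case. By induction on $|E|$ and \eqref{etheta}, $\Theta'=\Theta$ always, and both statements follow.
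\end{proof}

\begin{lemma}[The Fundamental Lemma]\label{lfund}
The sheaf $\cF_\Gamma$ is flat over $A$. If $e$ is not a bridge and $\pi:C^E\to C^{E\smin e}$ is the projection, then
$$\mathbf{R}\pi_*\cF_\Gamma=\cF_{\Gamma\smin e}.$$
\end{lemma}

\begin{proof}
Call $m\in\Z^E$ {\em large} if $m\ge0$ and its support contains a spanning tree. In that case $H^0(\cF_\Gamma(m))=\Theta(\Gamma^m)$, where $\Gamma^m$ has $m_f$ parallel copies of each edge $f$. We first prove, by induction on $|E|$, both flatness and
\begin{equation}\label{evan}
H^p(C^E,\cF_\Gamma(m))=0\quad\text{for $p>0$ and $m$ large.}
\end{equation}
By Lemma \ref{leasy}(1), we may assume that there are no loops. Let $U=(C\smin o)^E$, an affine scheme. Then
$$\varinjlim_mH^p(C^E,\cF_\Gamma(m))=H^p(U,\cF_\Gamma).$$
For $p=0$, this and Lemma \ref{ltheta} give flatness on $U$. At any other point some $x_f$ equals $o$, and flatness follows from Lemma \ref{leasy}(3) and induction. Next, by \eqref{econ}, each edge $f$ gives an exact sequence
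$$0\to\cF_\Gamma(m)\to\cF_\Gamma(m+f)\to\cF_{\Gamma/f}(m|_{E\smin f})\to0.$$
The last map is onto on $H^0$, by Lemma \ref{ltheta} for $\Gamma^{m+f}$. The last sheaf has no higher cohomology, by induction. So for $p>0$ the maps of the direct system are injective. Its limit is zero, which proves \eqref{evan}.

Since $\pi$ maps $H_\Gamma$ isomorphically onto $H_{\Gamma\smin e}$, we have $\pi_*\cF_\Gamma=\cF_{\Gamma\smin e}$. Also $R^p\pi_*=0$ for $p\ge2$, because $C$ is covered by two affine charts. Let $m_e=0$ and $m_f=n\geq1$ for $f\neq e$. The Leray spectral sequence gives an exact sequence
$$H^1(\cF_\Gamma(m))\to H^0((R^1\pi_*\cF_\Gamma)(m))\to H^2(\cF_{\Gamma\smin e}(m)),$$
whose ends vanish by \eqref{evan}. A quasi-coherent sheaf which has no sections after twisting by any positive power of an ample bundle is zero. Hence $R^1\pi_*\cF_\Gamma=0$.
\end{proof}

Let $R$ be an $A$-algebra, and $P=(P_e)_{e\in E}$ a family of bounded complexes of vector bundles on $C_R$. The structure sheaf of a point of $G$ is allowed, by way of its two-term resolution. Put
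$$K(\Gamma;P)=\RG\Bigl(C_R^E,\ (\cF_\Gamma)_R\otimes\bigotimes_ex_e^*P_e\Bigr).$$
We compute this by the \v{C}ech complex of a fixed $\mathbb{G}_m$-invariant finite affine cover of $C^E$. It is a bounded complex of flat modules, compatible with change of $R$. Morphisms in different variables $P_e$ act on it and commute in the graded sense.

\begin{proposition}\label{prules}
There are the following quasi-isomorphisms. The first three are natural in those $P_f$ which are not prescribed.
\begin{enumerate}
\item $K(\Gamma;P)\simeq K(\Gamma\smin e;P)$ if $P_e=\cO$ and $e$ is not a bridge.
\item $K(\Gamma;P)\simeq K(\Gamma/e;P)$ if $P_e=\cO_o$ and $e$ is not a loop.
\item $K(\Gamma;P)\simeq\RG(P_e)\otimes K(\Gamma/e;P)$ if $e$ is a bridge, and $K(\Gamma;P)\simeq P_e|_o\otimes K(\Gamma\smin e;P)$ if $e$ is a loop.
\item $K(\Gamma;P)\simeq K(\Gamma;(\tau_{t_e}^*P_e\otimes\cL_{w_e}))$ for $t\in H_\Gamma(R)$ and $w\in W_\Gamma(R)$, if $\operatorname{Pic}R=0$.
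\end{enumerate}
\end{proposition}

\begin{proof}
Parts (1)--(3) follow from Lemmas \ref{leasy} and \ref{lfund} and the projection formula. For (4), first let $t$ and $w$ be the universal points, over a base which is flat over $A$. There the pullback of $\cF_\Gamma$ is still $\iota_*\cO$. It is invariant under $\tau_t$, which preserves $H_\Gamma$. By Lemma \ref{lsquare}, tensoring it with $\bigotimes x_e^*\cL_{w_e}$ changes it only by a line bundle from the base. Now pull these isomorphisms back to $R$.
\end{proof}

\section{Reidemeister 1 and 2}\label{sr2}

It is convenient to allow arbitrary {\em multiplicities} $m\in\Z^E$ in place of $\epsilon$. Put
$$\Lambda(\Gamma,m)=\Z^E/(\cZ+m\cB).$$
For an abelian group $M$, the group $\operatorname{Hom}(\Lambda(\Gamma,m),M)\subset M^E$ consists of the coboundaries of the {\em harmonic} functions $\phi$ from the vertices to $M$. These are the functions with $\sum m_e(\phi(v)-\phi(v'))=0$ at each vertex $v$, the sum being over the edges $e=vv'$.

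For a field $k$ over $A$ and $u\in G(k)^E$, put
$$K(\Gamma,m;u)=K(\Gamma;(\cO(m_e[o])\otimes\cL_{u_e})).$$
We have $\tau_t^*(\cO(n[o])\otimes\cL_s)\cong\cO(n[o])\otimes\cL_{s-nt}$. So by Proposition \ref{prules}(4),
\begin{equation}\label{eclass}
\parbox{3.9in}{up to quasi-isomorphism, $K(\Gamma,m;u)$ depends only on the class of $u$ in $\Lambda(\Gamma,m)\otimes G(k)$.}
\end{equation}

Let $\sh{\mu,\nu}$ be the shift which raises cohomological degree by $\mu$ and internal degree by $\nu$. We say that $(\Gamma,m)$ {\em reduces} to $(\Gamma',m')$ {\em with shift} $\sh{\mu,\nu}$ if $E'\subset E$ and
\begin{itemize}
\item[(a)] $\mathbf{R}\pi_*\cF_\Gamma(m)\cong\cF_{\Gamma'}(m')\sh{\mu,\nu}$ for the projection $\pi:C^E\to C^{E'}$;
\item[(b)] the inclusion $\Z^{E'}\subset\Z^E$ induces $\Lambda(\Gamma',m')\cong\Lambda(\Gamma,m)$.
\end{itemize}
Then the derived global sections of the two sheaves agree up to the shift. So do $K(\Gamma,m;u)$ and $K(\Gamma',m';u')$, whenever the classes of $u$ and $u'$ correspond. Indeed, by (b) and \eqref{eclass} we may take $u$ to be $u'$ extended by $o$, and then apply (a), base change and the projection formula. To verify (b), it suffices to check that restriction to $E'$ is bijective on coboundaries of harmonic functions, for every $M$.

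\begin{proposition}\label{pr2}
Each of the following operations is a reduction.
\begin{enumerate}
\item Deleting an edge of multiplicity $0$ which is not a bridge, with shift $\sh{0,0}$.
\item Deleting a loop $e$, with shift $\sh{0,m_e}$.
\item Deleting an edge $e$ parallel to $f$ and adding $m_e$ to $m_f$, with shift $\sh{0,0}$.
\item Contracting a bridge of multiplicity $1$, resp.\ $-1$, with shift $\sh{0,0}$, resp.\ $\sh{1,1}$.
\item Contracting the edges $yb$, $yc$ at a vertex $y$ of valence $2$, where $b\ne c$ and the multiplicities are $1$, $-1$, with shift $\sh{1,1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (1)--(3) the harmonic functions do not change. In (4), a harmonic function has equal values at the ends of the bridge. In (5), harmonicity at $y$ says that $\phi(b)=\phi(c)$, harmonicity at $b$ determines $\phi(y)$, and what remains is harmonicity on the contracted graph. This proves (b).

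For (1)--(4), condition (a) follows from Lemmas \ref{lfund} and \ref{leasy}, since $\RG(\cO([o]))=A$ and $\RG(\cO(-[o]))=A\sh{1,1}$.

For (5), the projection formula lets us assume that all other multiplicities are $0$. Add an edge $g=bc$ to get a graph $\Gamma^+$. Let $\Gamma_0$ be $\Gamma^+$ with $y$ removed, and let $\pi_0$ forget the two edges at $y$. Apply $\mathbf{R}\pi_{0*}$ to
$$0\to\cF_{\Gamma^+}(yb-yc)\to\cF_{\Gamma^+}(yb)\to\cF_{\Gamma^+/yc}(yb)\to0.$$
The middle term gives $\cF_{\Gamma_0}$, by (1) and (4). The last gives $\cF_{\Gamma_0}(g)$, by (3). The map between them is $\cF_{\Gamma_0}$-linear and sends $1$ to the canonical section. By \eqref{econ}, it is injective with cokernel $\cF_{\Gamma_0/g}\sh{0,1}$. Thus
$$\mathbf{R}\pi_{0*}\cF_{\Gamma^+}(yb-yc)\cong\cF_{\Gamma_0/g}\sh{1,1}.$$
Now forget the coordinate $g$, and use Lemma \ref{lfund} on the left.
\end{proof}

On the black graph, a Reidemeister 1 move removes a loop or a pendant edge. A Reidemeister 2 move between connected projections removes two edges of opposite heights. Either they are parallel, which is (3) followed by (1), or they are as in (5). (If $b=c$ there, the new projection is disconnected.) The following table gives the shift, and the amounts by which $n_0,r,n_-,n_+$ drop.
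$$\begin{array}{l|c|cccc}
&\text{shift}&n_0&r&n_-&n_+\\\hline
\text{loop of height }0&\sh{0,1}&1&0&1&0\\
\text{loop of height }1&\sh{0,-1}&0&0&0&1\\
\text{pendant edge of height }0&\sh{0,0}&1&1&0&1\\
\text{pendant edge of height }1&\sh{1,1}&0&1&1&0\\
\text{parallel pair}&\sh{0,0}&1&0&1&1\\
\text{pair in series}&\sh{1,1}&1&2&1&1
\end{array}$$
In every row, the bidegree \eqref{ebideg} is preserved.

\section{Reidemeister 3}\label{sr3}

A Reidemeister 3 move replaces a star $ya,yb,yc$, whose multiplicities $\pm1$ are not all equal, by the triangle $bc,ac,ab$ with the respective opposite multiplicities. By Proposition \ref{pr2}(1), we may first add the triangle with multiplicities $0$.

\begin{proposition}\label{pr3}
Let $\Gamma_0$ contain a triangle $ab,ac,bc$. Let $\Gamma$ be obtained by adding a vertex $y$ and edges $ya,yb,yc$ of multiplicities $1,1,-1$. Removing $y$ and adding $1,-1,-1$ to the multiplicities of $ab,ac,bc$ is a reduction with shift $\sh{0,1}$.
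\end{proposition}

\begin{proof}
Harmonicity at $y$ says that $\phi(y)=\phi(a)+\phi(b)-\phi(c)$. With this value, the star contributes to the equations at $a,b,c$ exactly what the triangle does. This proves (b).

For (a), we may again assume that all other multiplicities are $0$. Suppose first that $a,b,c$ are distinct. Write $\cF_0=\cF_{\Gamma_0}$ and $\cV=\mathbf{R}\pi_*\cF_\Gamma(ya+yb)$. Apply \eqref{econ} to the edge $ya$, and use Proposition \ref{pr2}(1),(3),(4). We find that $\cV$ is a sheaf, and an extension of $\cF_0$-modules
$$0\to\cF_0\to\cV\to\cF_0(ab)\sh{0,1}\to0.$$
So $\cV$ is locally free of rank $2$ over $\cF_0$, with determinant $\cF_0(ab)\sh{0,1}$. Applying \eqref{econ} to $yc$, we see that $\mathbf{R}\pi_*\cF_\Gamma(ya+yb-yc)$ is the complex
$$\rho:\cV\to\cF_0(ac+bc)$$
in degrees $0$ and $1$. On $\cF_0\subset\cV$, the map $\rho$ is the canonical inclusion.

We claim that $\rho$ is onto. Over $G^{E(\Gamma_0)}$, the sheaf $\cF_0$ is the structure sheaf of $H_{\Gamma_0}$. A point of $H_{\Gamma_0}$ assigns points $\phi(a),\phi(b),\phi(c)$ of $G$ to the three vertices, say with $\phi(a)=o$. There $\rho$ evaluates sections of $\cO([\phi(a)]+[\phi(b)])$ at $\phi(c)$. This is onto, because a line bundle of degree $1$ on an integral cubic has no $H^1$.

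Now let $\mathcal{N}$ be the cokernel of $\rho$, and consider the ideals $\mathcal{I}=\cF_0(-ac)$ and $\mathcal{J}=\cF_0(-bc)$ of $\cF_0$. Then $\mathcal{I}\mathcal{J}\mathcal{N}=0$. By \eqref{econ}, $\mathcal{N}/\mathcal{I}\mathcal{N}$ is the cokernel of the induced map of invertible modules
$$\cF_{\Gamma_0/ac}(ab)\to\cF_{\Gamma_0/ac}(ac+bc).$$
On a small open set $U$, this map is multiplication by a section of $\cF_{\Gamma_0/ac}$, that is, by a function on $U\cap H_{\Gamma_0/ac}$. By the preceding paragraph the function vanishes nowhere, so it is a unit of $\cF_{\Gamma_0/ac}(U)$. Hence $\mathcal{N}=\mathcal{I}\mathcal{N}$. Similarly $\mathcal{N}=\mathcal{J}\mathcal{N}$, and so $\mathcal{N}=0$.

It follows that
$$\ker\rho\cong\det\cV\otimes_{\cF_0}\cF_0(-ac-bc)=\cF_0(ab-ac-bc)\sh{0,1},$$
which is (a). If $a,b,c$ are not distinct, attach three new vertices to them by new edges $g$, and move the star and the triangle to the new vertices. Apply the case just proved, and take the derived restriction to $x_g=o$ for the three edges $g$. By \eqref{econ}, this contracts them.
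\end{proof}

In passing from this star to the triangle, $n_0$ and $r$ drop by $1$ and $n_\pm$ do not change, so \eqref{ebideg} is preserved. For a star with multiplicities $-1,-1,1$, add two edges $ab$ of multiplicities $1,-1$. The first forms a triangle with $ya,yb$, which we replace by a star using Proposition \ref{pr3}. Proposition \ref{pr2}(5) then applies at $y$, and gives the required triangle. The total shift is $\sh{1,0}$, while $n_0$ rises by $1$ and $r$ drops by $1$. So \eqref{ebideg} is again preserved.

\begin{corollary}\label{cinv}
The complex \eqref{edef}, with the bigrading \eqref{ebideg}, depends up to quasi-isomorphism only on $L$. For two connected projections of $L$, there is an isomorphism $\Lambda(\Gamma,\epsilon)\cong\Lambda(\Gamma',\epsilon')$ such that $K(\Gamma,\epsilon;u)\simeq K(\Gamma',\epsilon';u')$, preserving $i$, whenever the classes of $u$ and $u'$ correspond.
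\end{corollary}

\begin{proof}
We need the standard fact that two connected colored projections of $L$ are related by Reidemeister moves through connected projections. Vogel's moves \cite{vog} only add crossings, and turn a connected projection into a closed braid. Braid relations and Markov moves can be carried out while keeping a copy of the word $\prod_\ell\sigma_\ell\sigma_\ell^{-1}$ in the braid. Finally, sweeping one arc over the whole sphere exchanges the two colors, and the projection stays connected since a $4$-valent graph has no bridge.
\end{proof}

\section{The cusp and odd Khovanov homology}\label{scusp}

Let $p_e,w_e\in G(R)$ and $P_e=\cL_{w_e}(\epsilon_e[p_e])$. There are exact triangles $P_e^1\to P_e\to P_e^0$, where
$$\begin{array}{lll}
P_e^0=\cL_{w_e}([p_e])|_{p_e},&P_e^1=\cL_{w_e}&\text{if }h(e)=0,\\[1ex]
P_e^0=\cL_{w_e},&P_e^1=\cL_{w_e}|_{p_e}[-1]&\text{if }h(e)=1.
\end{array}$$
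Thus we may replace $P_e$ by $P_e^0\oplus P_e^1$, with the differential perturbed by a closed map $\partial_e:P^0_e\to P^1_e$ of degree $1$. For $h(e)=1$ we take $\partial_e$ to be evaluation at $p_e$. This gives a cube
\begin{equation}\label{ecube}
K(\Gamma;P)\simeq\Bigl(\bigoplus_{I\in\{0,1\}^E}K_I,\ d_0+\sum_e\partial_e\Bigr),\qquad K_I=K(\Gamma;(P_e^{I_e})).
\end{equation}
The complex $P_e^{I_e}$ is supported at a point exactly when $e$ belongs to
$$S=S(I)=\{e\mid I_e=h(e)\}.$$
Let $\md_I$ be the boundary of a regular neighborhood of the subgraph formed by all the vertices and the edges in $S$. In the usual convention, this is the $I$-resolution of the mirror image of $\md$.

For the rest of this section, $R=A$ and $p_e=w_e=o$. Put $M_I=H^*(K_I)$ and $|I|=\sum I_e$.

We recall the reduced complex of \cite{ors}. Let $V_I$ be the group of integral combinations of the circles of $\md_I$ with coefficient sum $0$. Each edge $e$ gives an oriented arc with ends on $\md_I$. It runs along $e$ if $e\notin S$, and along $e$ turned counter-clockwise by $90^\circ$ if $e\in S$. Let $\gamma_e\in V_I$ be the circle at its head minus the circle at its tail. The group at the vertex $I$ is $\bigwedge V_I$. An edge of the cube in the direction $e$ carries the quotient map by $\gamma_e$ if it is a merge, and exterior multiplication by $\gamma_e$ if it is a split. These maps are multiplied by signs so that all squares anticommute.

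This leaves one case open. A square is {\em exceptional} if its two arcs lie on one circle and their ends alternate. Both composites then vanish. Such squares have two types, X and Y, which are interchanged by reversing either arc. One requires the product of the four signs to be $+1$ on all the squares of one type, and $-1$ on those of the other. The two possible conventions give isomorphic homology (see \cite{ors} and \cite[Theorem 2]{mw1}).

The complex $P_e^{I_e}$ is a shift of $\cO$ or of $\cO_o$. In both cases its self-$\operatorname{Ext}^1$ is free of rank $1$, and its self-$\operatorname{Ext}^2$ is zero. Let $t\in G(A[\delta]/\delta^2)$ be the point with $z(t)=\delta$. The first order deformations $\cL_t$ of $\cO$ and $\tau_t^*\cO_o$ of $\cO_o$ give generators of the two groups $\operatorname{Ext}^1$. Let $g_e$ be the resulting operator of degree $1$ on $M_I$. These operators anticommute and have square zero.

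\begin{lemma}\label{lvertex}
Letting $\gamma_e$ act as $g_e$ makes $M_I$ a free module of rank $1$ over $A\otimes\bigwedge V_I$. It has an $A$-basis lying in degree $j=|I|-n_+$.
\end{lemma}

\begin{proof}
Choose a spanning tree $T$ such that $T\cap S$ is a maximal forest in $S$. Contract $T\cap S$, and delete the edges outside $T\cup S$. Only bridges and loops remain, so by Proposition \ref{prules}, up to a shift,
\begin{equation}\label{evertex}
K_I\simeq\bigotimes_{e\in T\smin S}\RG(\cO)\otimes\bigotimes_{e\in S\smin T}\cO_o\otimes^{\mathbf{L}}\cO_o.
\end{equation}
Hence $M_I$ is free of rank $1$ over the exterior $A$-algebra on the $g_e$ with $e$ in the symmetric difference $S\triangle T$. The cohomology of each factor has a basis on which the cohomological and internal degrees agree. The shift contributes $-1$ to their difference for each edge of height $0$ in $S$, and $1$ for each edge of height $1$ in $S$. The total is $|I|-n_0$, which gives the value of $j$.

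For $c\in\cZ$ and $b\in\cB$, we claim that
\begin{equation}\label{erel}
\sum_{e\notin S}c_eg_e=0,\qquad\sum_{e\in S}b_eg_e=0.
\end{equation}
Tensoring with $\cL_t$ does not deform $\cO_o$, and translation does not deform $\cO$. So the two sums are the Bockstein operators of the deformations of $K_I$ given by $c\otimes t\in W_\Gamma$ and by $b\otimes t\in H_\Gamma$. These deformations are trivial by Proposition \ref{prules}(4), which proves the claim.

The $\gamma_e$ also satisfy \eqref{erel}, because a closed path in $\Gamma$ or in its dual graph has intersection number $0$ with each circle of $\md_I$. They generate $V_I$, since $\md$ is connected. The relations \eqref{erel} for the fundamental circuits and bonds of $T$ express all the generators through those in $S\triangle T$, and $\md_I$ has $|S\triangle T|+1$ circles. Therefore \eqref{erel} is a presentation of $V_I$, and the $\gamma_e$ with $e\in S\triangle T$ form a basis.
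\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}(1),(2)]
Filter \eqref{ecube} by $|I|$. As the $M_I$ are free, there is a quasi-isomorphism to \eqref{ecube} from a complex
\begin{equation}\label{emodel}
K(\md)=\Bigl(\bigoplus_IM_I,\ d_1+d_2+\cdots\Bigr),
\end{equation}
where $d_\ell$ raises $|I|$ by $\ell$ and $d_1$ is induced by $\sum\partial_e$. To construct it, use descending induction on $|I|$, and lift a homogeneous basis of $M_I$ to $d_0$-cocycles. After a correction by terms of higher filtration, the coboundaries of the lifts come from cocycles of the part already constructed, and these define the differential.

Quasi-isomorphic bounded complexes of free graded modules are homotopy equivalent. So Corollary \ref{cinv} proves (1), since for a knot $n_\pm$ do not depend on the orientation. By Lemma \ref{lvertex},
\begin{equation}\label{eentries}
\text{the entries of $d_\ell$ are elements of $A$ of internal degree $\ell-1$.}
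\end{equation}
Thus setting all $a_n=0$ leaves only $d_1$, which we must identify.

Let $m_I$ be a homogeneous generator of the module $M_I$ of Lemma \ref{lvertex}. It is unique up to sign, because $A^\times=\{\pm1\}$. We use the right action $m\gamma_e=(-1)^{|m|}g_em$, where $|m|$ is the cohomological degree, and identify $\omega\in\bigwedge V_I$ with $m_I\omega$. By \eqref{evertex}, $|m_I|$ is the number of edges of height $1$ in $S$, minus $|S\smin T|$. For $\omega\in\bigwedge^pV_I$, formula \eqref{ebideg} then gives
$$2(j-i)=\operatorname{rank}V_I-2p+|I|+n_--2n_+,$$
which is the quantum degree for the mirror image.

Up to shift, $\partial_e$ is a generator of one of the modules $\operatorname{Hom}(\cO,\cO_o)$, $\operatorname{Ext}^1(\cO_o,\cO)$. Let $\partial'_e:P_e^1\to P_e^0$, a map of degree $0$, be a generator of the other. The sequence $0\to\cO\to\cO([o])\to\cO_o\to0$ shows that both composites generate $\operatorname{Ext}^1$. So
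\begin{equation}\label{eback}
\partial_e\partial_e'=\kappa g_e,\qquad\partial'_e\partial_e=\kappa'g_e,
\end{equation}
with signs $\kappa,\kappa'$ depending only on $h(e)$. Both maps commute with the right action of $\gamma_f$ for $f\neq e$.

Consider an edge of the cube in the direction $e$. At its end with more circles, we can choose $T$ in \eqref{evertex} so that $e\in S\triangle T$. Then $\partial_e$ and $\partial'_e$ act on a single tensor factor, through the functor $\RG(-)$ or $(-)|_o$. In either case this factor has cohomology of rank $2$ at that end and of rank $1$ at the other. By \eqref{eback} and degrees, the map from rank $2$ to rank $1$ sends the generator to a generator and kills the image of $g_e$. The map in the other direction sends a generator to $\pm g_e$ times the generator. Thus $\partial_e$ and $\partial_e'$ are, up to sign, the merge and split maps recalled above. Since $d_1^2=0$, it remains to examine the exceptional squares.

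The arcs of an exceptional square lie on opposite sides of their circle, so they belong to edges $e,f$ of heights $0,1$. Index the vertices of the square by $(I_e,I_f)$, and write
$$\begin{array}{ll}
\partial_em_{00}=s_1m_{10}\gamma_e,&\partial_fm_{10}=s_2m_{11},\\[.5ex]
\partial_fm_{00}=s_3m_{01}\gamma_f,&\partial_em_{01}=s_4m_{11}.
\end{array}$$
The elements $m_{00},m_{10},m_{01}$ have the same cohomological degree $p$. By \eqref{eback},
$$\partial_e'm_{10}=(-1)^p\kappa s_1m_{00},\qquad\partial'_em_{11}=(-1)^p\kappa's_4m_{01}\gamma_e.$$
Evaluating $\partial'_e\partial_f=\partial_f\partial_e'$ on $m_{10}$, we obtain
$$\gamma_e=\kappa\kappa's_1s_2s_3s_4\,\gamma_f\quad\text{in }V_{01}.$$
In $\md_{01}$ the two arcs join the same two circles, so $\gamma_e=\lambda\gamma_f\neq0$ for a sign $\lambda$. Apart from the directions of the arcs, the configuration formed in $\md_{00}$ by the circle and the arcs $e,f$ is unique up to an orientation-preserving homeomorphism of $S^2$. Reversing either arc changes both $\lambda$ and the type. So $s_1s_2s_3s_4=\kappa\kappa'\lambda$ has one value on all squares of type X, and the other value on all squares of type Y. This proves (2).
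\end{proof}

\section{The node and spanning trees}\label{snode}

Let $k$ be a field with the cubic $Y^2+XY=X^3$. This curve is $\mathbb{P}^1$, with a coordinate $s$, in which $0$ and $\infty$ are identified. We have $G(k)=k^\times$, and $o$ is $s=1$. Multiplication by $(s-w)/(s-1)$ identifies $\cL_w$ with the sheaf of functions $\varphi$ on $\mathbb{P}^1$ such that
$$\varphi(0)=w\varphi(\infty).$$
This trivializes $\cL_w$ over $G$. The trivializations are compatible with tensor products, and with pullback along $s\mapsto\lambda s^{\pm1}$, which turns $\cL_w$ into $\cL_{w^{\pm1}}$.

Let $\alpha,\beta$ be admissible weights. Since $\cZ$ and $\cB$ are direct summands of $\Z^E$, there are $p,w\in(k^\times)^E$ with $\alpha(c)=\prod p_e^{c_e}$ and $\beta(b)=\prod w_e^{b_e}$. Put $u_e=p_e^{\epsilon_e}w_e$.

\begin{proposition}\label{ptree}
We have $\Psi\circ\Psi=0$, and $(C(\md,\alpha,\beta),\Psi)$ is quasi-isomorphic to $K(\Gamma,\epsilon;u)$, graded by $i$.
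\end{proposition}

\begin{proof}
The complex $K(\Gamma,\epsilon;u)$ is the cube \eqref{ecube} for these $p$ and $w$. We compute $K_I$ by Proposition \ref{prules}. A translation by $H_\Gamma(k)$ does not change $\alpha$, and can make $p_e=1$ on any given forest.

Suppose that $S$ contains a circuit $c$, and let $f$ be one of its edges. Make $p_e=1$ on the other edges of $c$, and contract them. Then $f$ is a loop with $p_f=\alpha(c)^{\pm1}\neq1$, so $K_I$ is acyclic.

Suppose that $S$ is a forest but not a spanning tree. Make $p_e=1$ on $S$, and contract $S$. Multiplying $w$ by an element of $W_{\Gamma/S}(k)$, make $w_e=1$ outside a spanning tree of $\Gamma/S$, and delete those edges. At least one edge $e$ remains. It is a bridge, and $w_e=\beta(b)\ne1$ for a bond $b$ of $\Gamma$. Since $\RG(\cL_{w_e})=0$, the complex $K_I$ is again acyclic.

Finally, suppose that $S=T$ is a spanning tree, so that $|I|=h(T)$. Let $x^T$ be the point of $H_\Gamma$ with $x^T_e=p_e$ for $e\in T$. The cohomology of $K_I$ is a line, the tensor product of the fibers at $x^T$ of the line bundles involved. The trivializations above, and the residue $\varphi\mapsto\operatorname{Res}_{p_e}\varphi\,ds/s$ on $\cO([p_e])|_{p_e}$, give it a basis element, which we call $T$. Its cohomological degree is the number of edges of height $1$ in $T$. So by \eqref{ebideg}, $i=(h(T)-n_-)/2$.

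Retract each $K_I$ onto its cohomology. The homological perturbation lemma gives a differential on the span of the trees which computes the cohomology of \eqref{ecube}. Its component from $I$ to $I'$ vanishes unless $I<I'$, and depends only on the face between $I$ and $I'$. By degrees, $|I'|=|I|+2$. So the only components go from $T$ to $T'=(T\smin e)\cup f$ with $h(e)=0$, $h(f)=1$.

Let $b,c$ be as in \eqref{epsi}. On the face in question, $x_g=p_g$ for all $g\in T\smin e$. The graph $\Gamma/(T\smin e)$ has two vertices. So by Lemma \ref{leasy} and translation invariance, the restriction of $\cF_\Gamma$ is the structure sheaf of $C$, embedded by
$$s\mapsto(x_g^Ts^{b_g})_{g\in E}.$$
On this curve, $\bigotimes x_g^*\cL_{w_g}$ is $\cL_{\beta(b)}$, compatibly with the trivializations. The point $x_e=p_e$ is $s=1$. Since $\prod(x_g^T)^{c_g}=1$, we have $\alpha(c)=(p_f/x_f^T)^{c_f}$. As $c_f=b_f$, the point $x_f=p_f$, which is $x^{T'}$, is $s=\alpha(c)$.

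The required component is the connecting homomorphism from the part $I_f=0$ of the face to the part $I_f=1$. It takes the section of $\cL_{\beta(b)}([1])$ with residue $1$ at $s=1$, evaluates it at $\alpha(c)$, and multiplies by the Koszul sign $(-1)^{n(T,f)}$ of $\partial_f$. That section is
$$\varphi(s)=\frac1{1-\beta(b)}-\frac1{1-s},$$
since it has the stated residue and $\varphi(0)=\beta(b)\varphi(\infty)$. This gives \eqref{epsi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2} and Theorem \ref{t1}(3)]
Extending the field does not change dimensions, so let $k$ be algebraically closed. We have $\operatorname{Hom}(\Lambda(\Gamma,\epsilon),\Z)=N(\md)$. Since $k^\times$ is divisible,
$$\Lambda(\Gamma,\epsilon)\otimes k^\times=\operatorname{Hom}(N(\md),k^\times).$$
The class of $u$ sends $b$ to $\prod u_e^{b_e}=\alpha(\epsilon b)\beta(b)$, so it is the holonomy. Proposition \ref{ptree}, \eqref{eclass} and Corollary \ref{cinv} now give the equality of dimensions in Theorem \ref{t2}. If $\det(L)\neq0$, the class of $u$ is trivial, so $K(\Gamma,\epsilon;u)\simeq K(\md)\otimes_Ak$. This is Theorem \ref{t1}(3).

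Genericity does not depend on the basis of $N(\md)$. Two generic holonomies with values in fields of the same characteristic become equal under suitable embeddings into a common field. So they give the same dimensions.

A split link has a connected projection in which two parallel edges of opposite heights form a bond. Proposition \ref{pr2}(3) replaces them by a bridge $f$ of multiplicity $0$. The coordinate at $f$ is then a non-zero element of $\operatorname{Hom}(\Lambda,\Z)$, so $u_f\ne1$ for generic holonomy. By Proposition \ref{prules}(3), the complex has the tensor factor $\RG(\cL_{u_f})=0$.
\end{proof}

\section{Smooth cubics, and a few consequences}\label{ssmooth}

\begin{proof}[Proof of Theorem \ref{t1}(4)]
Where the discriminant is invertible, $\iota$ is a closed embedding. So $K(\md)\otimes_Ak$ computes the cohomology of $\mathcal{M}=\cO(\epsilon)$ on the abelian variety $\cB\otimes C_k\cong C_k^r$. The homomorphism $\phi_{\mathcal{M}}$ to the dual variety is given by the matrix of $Q$.

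We use the Riemann--Roch and index theorems \cite[\S16]{mum}. They say that the Euler characteristic satisfies $\chi(\mathcal{M})^2=\deg\phi_{\mathcal{M}}$. If this is non-zero, then $\mathcal{M}$ has a single non-zero cohomology group. Its degree is the number of positive roots of the polynomial $n\mapsto\chi(\mathcal{M}\otimes\mathcal{A}^n)$, for any ample $\mathcal{A}$. For the product principal polarization $\mathcal{A}$, this polynomial is $\pm\det(Q+n)$. So the group has dimension $|\det Q|$ and degree $(r-\operatorname{sign}Q)/2$. By \eqref{ebideg} and \eqref{egl}, it lies in degree $i=\sigma(L)/2$.
\end{proof}

For any cubic over a field $k$, the filtration of \eqref{emodel} by $|I|$ gives a spectral sequence converging to $H^*(K(\md)\otimes_Ak)$. By Theorem \ref{t1}(2), its $E_2$-term is the reduced odd Khovanov homology over $k$ of the mirror image of $L$. In characteristic $2$, this is ordinary reduced Khovanov homology \cite{ors}. The nodal cubic therefore gives the following.

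\begin{corollary}
If $\det(L)\neq0$, there is a spectral sequence from the reduced Khovanov homology over $\F_2$ of the mirror image of $L$ to an $\F_2$-form of the BOS cohomology of $L$. Its differentials raise $i$ by $1$. In particular, the rank of BOS cohomology in degree $i$ is at most the rank of the corresponding diagonal of Khovanov homology.\qed
\end{corollary}

Elliptic curves with extra automorphisms give very sparse spectral sequences.

\begin{corollary}
Let $\det(L)\neq0$, and let $Kh(t,q)$ be the Poincar\'e polynomial of the reduced odd Khovanov homology of the mirror image of $L$ over a field $k$. If $n\in\{3,4,6\}$ is invertible in $k$, then
$$Kh(t,q)=P_0+\sum_{m\ge1}(1+t^{nm+1}q^{2nm})P_m,$$
where the Laurent polynomials $P_m$ have non-negative coefficients, and $P_0$ is a sum of $\det(L)$ monomials of the form $t^jq^{2j-\sigma(L)}$.
\end{corollary}

\begin{proof}
For $n=3,4,6$, take the cubics $Y^2+Y=X^3$, $Y^2=X^3+X$, $Y^2=X^3+1$. Their discriminants are $-27$, $-64$, $-432$, so they are smooth. Their only non-zero coefficient is $a_n$. By \eqref{eentries}, the differential of $K(\md)\otimes_Ak$ raises $|I|$ by $1$ modulo $n$. So from $E_2$ on, only the differentials $d_{nm+1}$ can be non-zero. Such a differential raises $j$ by $nm+1$ and $i$ by $1$, hence the quantum degree by $2nm$. The $E_\infty$-term is given by Theorem \ref{t1}(4).
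\end{proof}

For example, if the rational reduced odd Khovanov homology of a knot has rank greater than the determinant, then it is non-zero in two homological degrees whose difference is one of $7,13,19,\dots$.

\vspace{3mm}
\noindent{\bf Concluding remarks:} The question of \cite{kk} whether the spectral sequence from BOS cohomology to Heegaard Floer homology collapses is not settled here. It is also natural to ask whether the nodal fiber of $K(\md)$ is the complex of Szab\'o and Beier \cite{sz,bei}, and whether Daemi's complex \cite{dae} is the fiber at some elliptic curve over a Novikov ring. We have not proved either statement.

\end{document}
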